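\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\cx}{cx}
\newcommand{\sHom}{\underline{\mathrm{Hom}}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cI}{\mathcal{I}}

\begin{document}

\title{Idempotents, periodicity and the growth of tensor powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

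\begin{abstract}
We determine the rate $\gamma_G(M)$ at which the non-projective part of
$M^{\otimes n}$ grows, for every module $M$ over a finite group or finite
group scheme $G$ in characteristic $p$. We localize by tensoring with
idempotent modules, and show that in each localization the problem reduces to
the powers of one finite matrix. It follows that $\gamma_G(M)$ is the largest
value taken on $M$ by an explicit family of ring homomorphisms. In particular,
it is a cyclotomic integer, it satisfies
$\gamma_G(M\otimes M^*)=\gamma_G(M)^2$, and its only values strictly between
$1$ and $2$ are of the form $2\cos(\pi/p^m)$. This answers questions of Benson
and Symonds. We also show that $\gamma_G(M)^n$ gives the dimension of the
non-projective part up to a polynomial factor, whose degree we bound sharply.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be a finite group, or more generally a finite group scheme, over a
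field $k$ of characteristic $p>0$. Modules are finite dimensional unless we
say otherwise. Write $c(M)$ for the dimension of what remains of $M$ when a
maximal projective summand is removed. Benson and Symonds \cite{BS} introduced
the growth rate
\[
\gamma_G(M)=\lim_{n\to\infty}c(M^{\otimes n})^{1/n}.
\]
It is hard to compute from the definition, since the tensor powers of $M$
usually involve infinitely many indecomposable modules, which cannot be
classified. It has not been known whether $\gamma_G(M)$ is always algebraic.

Our method comes from Bruner's analysis \cite{Bruner} of the tensor powers of
$H^*BC_2$ over $\mathcal{A}(1)$. He isolates one Margolis homology by tensoring
with a stably idempotent module. The resulting local modules are periodic, and
all the tensor powers are then read off from a list of four. For an arbitrary
module $M$ we show that something of this survives. For each of Rickard's
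idempotents $L_\fp$ there is a finite list of modules $Z_i$, not killed by
$L_\fp$, with stable isomorphisms
\[
L_\fp\otimes Z_i\otimes M\;\simeq\;
\bigoplus_j\,(L_\fp\otimes Z_j)^{\oplus a_{ij}}.
\]
Locally, then, taking tensor powers of $M$ amounts to taking powers of the
matrix $(a_{ij})$.

Here is what we prove. We may take $k$ to be algebraically closed.

An \emph{additive point} $x$ of $G$, of \emph{level} $m\geq1$, is a subgroup
scheme $E$ of order $p^m$ together with an embedding of $E$ in $\Ga$. For a
finite group, this is an elementary abelian subgroup of rank $m$ with an
injective homomorphism to $(k,+)$. An additive point determines an element
$\alpha\in kE$ with $\alpha^p=0$, and so a Margolis homology
$\ker\alpha/\operatorname{im}\alpha^{p-1}$, whose dimension we call $h_x(M)$
(Definition~\ref{addpoint}). The K\"unneth formula fails for this homology, but
only by a bounded factor. We construct a ring homomorphism $d_x$ from the Green
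ring to $\Z[2\cos(\pi/p^m)]$ which is bounded above and below by constant
multiples of $h_x$ (Theorem~\ref{dx}). The appendix gives a finite formula for
it.

We then show that these local invariants determine the global one. If $M$ is
not projective and has complexity $\cx(M)$, then
\[
\gamma_G(M)=\max_x\,d_x(M)
\qquad\text{and}\qquad
1\;\leq\;\frac{c(M^{\otimes n})}{\gamma_G(M)^n}\;\leq\;C\,n^{\cx(M)-1}
\]
for a constant $C$ and all $n\geq 1$ (Theorem~\ref{main}).

Next, let $r$ be the Krull dimension of $H^*(G,k)$, which for a finite group is
the $p$-rank. We deduce the following (Corollary~\ref{answers}).
\begin{itemize}
\item $\gamma_G(M)$ is an algebraic integer, and lies in $\Z[2\cos(\pi/p^r)]$.
\item $\gamma_G(M\otimes M^*)=\gamma_G(M)^2$.
\item If $1<\gamma_G(M)<2$, then $\gamma_G(M)=2\cos(\pi/p^m)$ for some $m\leq r$.
\end{itemize}
The last section shows that neither the ring nor the exponent $\cx(M)-1$ can be
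improved in general.

The problem and several of our tools have a history, which we now record.
Benson and Symonds proved that $\gamma_G(M)$ is detected on elementary abelian
subgroups, and that it is at least $\sqrt2$ unless $M$ is projective or
endotrivial. They also found the value $2\cos(\pi/p^m)$ for the natural module
of $SL_2(p^m)$. The three statements above settle questions left open in
\cite{BS} and in Benson's memoir \cite{Benson}. Algebraicity would have followed
from their conjecture that $c(M^{\otimes n})$ eventually satisfies a linear
recurrence. Such recurrences were studied in \cite{CHU} for modules whose tensor
powers involve only finitely many indecomposables up to syzygy, but Meng
\cite{Meng} showed that the conjecture is false. The closest general result we
know is that of Coulembier, Etingof and Ostrik \cite{CEO}. They count the
summands of $M^{\otimes n}$ of dimension prime to $p$, and obtain a growth rate
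in $\Z[2\cos(\pi/p)]$. That count does not control the summands of dimension
divisible by $p$, as $\gamma_G$ must.

The numbers $2\cos(\pi/p^m)$ arise as Frobenius--Perron dimensions in the higher
Verlinde categories \cite{BEO}. The idea of reaching these from an elementary
abelian group by tensoring with a Steinberg module is due to Coulembier and
Flake \cite{CF1,CF2}. For ordinary groups, our Theorem~\ref{finite} is
essentially their conjecture. That conjecture is the subject of a recent
preprint of Sherman \cite{Sherman}, whose argument we have not been able to
compare with ours, and we claim no priority for it. We give a short proof which
also covers group schemes. It combines an almost split sequence, used in the
manner of Auslander and Carlson \cite{AC}, with a Perron--Frobenius argument of
a kind familiar from \cite{KMMZ}. The passage from a generic point to a closed
point in Section~\ref{sec:local} follows an idea of Benson, Iyengar, Krause and
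Pevtsova \cite{BIKP}.

\section{Recollections}

This section collects the standard results we need, in the form in which we
shall use them.

Every module splits as $X\cong X^{\red}\oplus(\text{projective})$, where
$X^{\red}$ has no projective summand, and $c(X)=\dim X^{\red}$. A module has no
projective summand exactly when $\soc(kG)$ annihilates it, and
$\soc(KG)\subseteq K\otimes\soc(kG)$ for any extension field $K$. Hence $c$ is
unchanged by field extension. \emph{From now on $k$ is algebraically closed.}

We write $\simeq$ for stable isomorphism, $\Sigma$ for $\Omega^{-1}$, and
$\sHom^*(X,Y)$ for the graded group of stable homomorphisms. The stable Green
ring $a(G)$ has the non-projective indecomposable modules as a basis. We let
$T$ be the direct sum of the simple modules, so that a module $N$, of any
dimension, is projective iff $\sHom^*(T,N)=0$.

\begin{lemma}\label{cprops}
The function $c$ is additive on direct sums, and
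\[
c(X\otimes Y)\leq c(X)c(Y),\qquad c(\Sigma^{\pm1}X)\leq \dim(kG)\,c(X).
\]
If $X\to Y\to Z\to\Sigma X$ is a triangle, then $c(Y)\leq c(X)+c(Z)$.
\end{lemma}

\begin{proof}
We have $X\otimes Y\simeq X^{\red}\otimes Y^{\red}$ and
$c(\Sigma^{\pm1}k)\leq\dim kG$. In a triangle, $Y$ is stably isomorphic to an
extension of $Z^{\red}$ by $X^{\red}$.
\end{proof}

Let $H$ be $H^*(G,k)$ if $p=2$, and its even part otherwise. It is a finitely
generated algebra, and each $\Ext^*(X,Y)$ is a finitely generated $H$-module
\cite{FS}. The support $\supp X\subseteq\Proj H$ is the support of
$\Ext^*(X,X)$. It contains those of $\Ext^*(X,Y)$ and $\Ext^*(Y,X)$.
Localization at $\fp\in\Proj H$ always means inverting the homogeneous elements
outside $\fp$. It does not distinguish $\Ext^*$ from $\sHom^*$.

\begin{theorem}[\cite{BCR,FP1,FP2,BIKP}]\label{supports}
Supports commute with field extension and have the following properties.
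\begin{enumerate}
\item $\supp X$ is empty iff $X$ is projective. Otherwise it has dimension
$\cx(X)-1$. Every closed subset is the support of a module.
\item $\supp(X\otimes Y)=\supp X\cap\supp Y$ and $\supp X^*=\supp X$. The cone
of a homogeneous $s\in H$ acting on $X$ has support $\supp X\cap V(s)$.
\item If $\supp X\subseteq\supp Y$, then $X$ lies in the thick tensor ideal of
the stable category generated by $Y$.
\end{enumerate}
\end{theorem}

Closed points are detected by nilpotent operators.

\begin{theorem}[\cite{FP1,FP2}]\label{pipoints}
Let $\fm$ be a closed point of $\Proj H$. There are a subgroup scheme
$E'\cong\mathbf{G}_{a(s)}\times(\Z/p)^t$ of $G$, with augmentation ideal
$I\subset kE'$, and a nonzero class $\xi\in I/I^2$, with the following property.
If $\beta\in I$ represents a nonzero multiple of $\xi$, then $\fm\in\supp X$ iff
$X$ is not free over $k[\beta]/(\beta^p)$.
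\end{theorem}

We shall localize using infinite dimensional idempotent modules. Call a module
$N$, of any dimension, \emph{$\fp$-local} if every homogeneous $s\notin\fp$ acts
bijectively on $\sHom^*(T,N)$.

\begin{theorem}[\cite{Rickard,BIK}]\label{idem}
For each $\fp\in\Proj H$ there is a module $L_\fp$, with
$L_\fp\otimes L_\fp\simeq L_\fp$, and a stable map $\eta:k\to L_\fp$ such that,
for finite dimensional $X$ and $Y$,
\begin{enumerate}
\item $\eta$ induces an isomorphism
$\sHom^*(X,Y)_\fp\cong\sHom^*(X,L_\fp\otimes Y)$, and
\item $\eta$ induces an isomorphism
$\sHom^*(L_\fp\otimes X,N)\cong\sHom^*(X,N)$ if $N$ is $\fp$-local.
\end{enumerate}
In particular, $L_\fp\otimes X\simeq0$ iff $\fp\notin\supp X$.
\end{theorem}

Let $U_n$ be the monic integer polynomial of degree $n$ with
$U_n(2\cos\phi)=\sin((n+1)\phi)/\sin\phi$. Its roots are simple, and are the
numbers $2\cos(j\pi/(n+1))$ for $1\leq j\leq n$. If $W$ is the natural module of
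$SL_2$, then $\Sym^nW$ has character $U_n(W)$. The tensor powers of $W$ and the
Steinberg modules $\Sym^{p^j-1}W$ are tilting modules, and tilting modules are
determined by their characters \cite[II.E]{Jantzen}. This gives the following.

\begin{prop}\label{cheb}
The modules $\Sym^{p^j-1}W$ are self-dual, and $\Sym^{p^j-1}W=U_{p^j-1}(W)$ in
the Green ring of $SL_2$.
\end{prop}

Finally, we use the Perron--Frobenius theorem. The spectral radius of an
irreducible non-negative matrix is a simple eigenvalue, with positive left and
right eigenvectors, so the corresponding spectral projection has positive
entries. If any non-negative matrix has a positive eigenvector, the
corresponding eigenvalue is its spectral radius.

\section{Additive points}

We begin by choosing, for each closed point, a convenient operator which
detects it.

Let $E\subset\Ga$ be a subgroup scheme of order $p^m$, with $m\geq1$, and put
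\[
q=p^{m-1},\qquad \theta=2\cos(\pi/p^m).
\]
Then $k[E]=k[t]/(P)$ for a monic additive polynomial $P$ of degree $p^m$. Let
$u^{(a)}\in kE$, for $0\leq a<p^m$, be the basis dual to the powers $t^a$. The
coproduct of $t^a$ is given by the binomial theorem, whatever $P$ may be, so
the $u^{(a)}$ multiply as divided powers. Thus $kE$ is the polynomial algebra on
$u^{(1)},u^{(p)},\dots,u^{(q)}$ modulo their $p$th powers. Setting
$\alpha=u^{(q)}$, we have
\[
kE=\Lambda\otimes k[\alpha]/(\alpha^p),
\]
where $\Lambda$ is spanned by the $u^{(a)}$ with $a<q$. The socle of $\Lambda$
is spanned by $\sigma=u^{(q-1)}$.

\begin{defn}\label{addpoint}
An \emph{additive point} $x$ of $G$, of level $m$, is a subgroup scheme
$E\subseteq G$ of order $p^m>1$ with a closed embedding $E\to\Ga$. For an
$E$-module $X$, let
\[
h_x(X)=\dim\bigl(\ker(\alpha|_X)/\alpha^{p-1}X\bigr).
\]
Let $W$ and $S$ be the submodules of $k[E]$ spanned by $1,t$ and by
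$1,t,\dots,t^{q-1}$, respectively, and let $P_x=kG\otimes_{kE}S$.
\end{defn}

Thus $h_x(X)$ counts the Jordan blocks of $\alpha$ of size less than $p$. The
module $W$ is the restriction of the natural module of $SL_2$, with $\Ga$ as the
unitriangular subgroup. Moreover $S\cong\Sym^{q-1}W$ and
$k[E]\cong\Sym^{p^m-1}W$.

\begin{lemma}\label{Sfacts}
The following hold.
\begin{enumerate}
\item $S\cong kE/(\alpha)$, and $S$ and $W$ are self-dual.
\item In $a(E)$ we have $U_{q-1}(W)=S$ and $U_{p^m-1}(W)=0$.
\item $\sHom^i_E(S,X)$ has dimension $h_x(X)$ for every $i$. So does
$\sHom^i_G(P_x,X)$, if $X$ is a $G$-module.
\item $h_x(X)=\dim\soc\bigl((S\otimes X)^{\red}\bigr)$, computed over $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\alpha$ kills $S$, and $t^{q-1}$ generates $S$ because
$\binom{q-1}{a}\not\equiv0 \pmod p$ for $a<q$. Comparing dimensions gives
$S\cong kE/(\alpha)$. The rest of (1) and (2) follows from
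Proposition~\ref{cheb}, since $k[E]$ is projective. Both $S$ and $P_x$ are
induced from the trivial module of $k[\alpha]/(\alpha^p)$, over which $kE$ and
$kG$ are free. Each non-free Jordan block has one dimensional Tate cohomology in
every degree, which proves (3). Finally,
$\sHom(S,X)=\sHom(k,S\otimes X)$. Since $kE$ is local, this is the socle of
$(S\otimes X)^{\red}$.
\end{proof}

\begin{prop}\label{enough}
For each closed point $\fm\in\Proj H$ there is an additive point $x$ such that
$\fm\in\supp X$ iff $h_x(X)\neq0$. For this point, $\supp P_x\subseteq\{\fm\}$.
\end{prop}

\begin{proof}
Take $E'$ and $\xi$ as in Theorem~\ref{pipoints}. The functor $\Hom(-,\Ga)$ is
an exact anti-equivalence from finite subgroup schemes of vector groups to
finite dimensional $k[F]$-modules, where $F$ is the Frobenius. It takes groups
of order $p^m$ to modules of dimension $m$ \cite[IV, \S3]{DG}. The space
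$\Hom(E',\Ga)$ is dual to $I/I^2$, so $\xi$ is a linear form on it. Let $D$ be
its quotient by the largest $k[F]$-submodule contained in $\ker\xi$. Then
$D=\Hom(E,\Ga)$ for a subgroup scheme $E\subseteq E'$, say of order $p^m$, and
$\xi$ descends to $D$. Put
\[
D_j=\{\chi\in D\mid \xi(F^i\chi)=0\text{ for }0\leq i<j\}.
\]
Each $D_{j+1}$ has codimension at most one in $D_j$, and $D_1\neq D_0$. If
$j\geq1$ and $D_j=D_{j+1}$, then $D_j$ is a submodule contained in $\ker\xi$, so
it is zero. Hence $\dim D_j=m-j$ for $j\leq m$.

Choose $\chi\neq0$ in $D_{m-1}$. Then $F^j\chi$ lies in $D_{m-1-j}$ but not in
$D_{m-j}$, so $\chi,F\chi,\dots,F^{m-1}\chi$ is a basis of $D$. Therefore $\chi$
embeds $E$ in $\Ga$. In the coordinate $t=\chi$ this basis is
$t,t^p,\dots,t^q$, and both $\xi$ and $\alpha$ vanish on all of it but $t^q$.
So $\alpha$ represents a nonzero multiple of $\xi$, which proves the first
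statement.

Suppose that $\supp P_x$ contains a closed point $\fm'\neq\fm$, and let $X$ have
support $\{\fm'\}$. Then $h_x(X\otimes T^*)=0$, so
$\sHom^*(T,P_x^*\otimes X)=0$ by Lemma~\ref{Sfacts}(3). Thus $P_x^*\otimes X$ is
projective, contrary to Theorem~\ref{supports}(2).
\end{proof}

\section{Reduction to finitely many modules}

In this section $E\subset\Ga$ is fixed and all modules are $E$-modules. We show
that tensoring with $S$ carries every module into a finite list. The first
lemma says that $0\to S\to S\otimes W\to S\to0$ is an almost split sequence.

\begin{lemma}\label{extend}
If $S$ is not a summand of $X$, then every homomorphism $S\to X$ extends over
the inclusion $S=S\otimes1\subset S\otimes W$.
\end{lemma}

\begin{proof}
Let $g_0=t^{q-1}\otimes1$ and $g_1=t^{q-1}\otimes t$. These generate
$S\otimes W$ over $\Lambda$. The coaction on $S\otimes W$ involves only powers
$t^a$ with $a\leq q<p^m$, so no reduction modulo $P$ occurs, and the coefficient
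of $t^q$ gives
\[
\alpha g_0=0,\qquad \alpha g_1=\sigma g_0 .
\]
The $kE$-module with these generators and relations has dimension at most $2q$,
so it is $S\otimes W$.

A homomorphism $S\to X$ is given by the image $v$ of $t^{q-1}$, subject to
$\alpha v=0$. If $\sigma v=\alpha w$, we extend it by sending $g_1$ to $w$. If
instead $\sigma v\notin\alpha X$, choose a linear form $\psi$ on $X$ with
$\psi(\alpha X)=0$ and $\psi(\sigma v)=1$. Then $y\mapsto(a\mapsto\psi(ay))$ is a
homomorphism $X\to\Hom_k(kE/(\alpha),k)$. Its composite with $S\to X$ is nonzero
on the socle of $S$, so it is injective. Both ends have dimension $q$, so the
composite is an isomorphism and $S$ is a summand of $X$.
\end{proof}

\begin{lemma}\label{reach}
If $h_x(X)\neq0$, then $S$ is a summand of $X\otimes W^{\otimes j}$ for some
$j<p^m-1$.
\end{lemma}

\begin{proof}
Suppose not, and let $\epsilon:W\cong W^*\to k$ be dual to the inclusion of $k$
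in $W$. By Lemma~\ref{extend} and adjunction, for $j<p^m-1$ every homomorphism
$S\to X\otimes W^{\otimes j}$ lifts along $1\otimes\epsilon$ to
$X\otimes W^{\otimes(j+1)}$. Hence every homomorphism $S\to X$ factors through
$1\otimes\epsilon^{\otimes(p^m-1)}$. But $\epsilon^{\otimes(p^m-1)}$ factors
through $\Sym^{p^m-1}W$, which is projective. So $\sHom(S,X)=0$, a
contradiction.
\end{proof}

\begin{defn}
Let $\cI$ be the set of isomorphism classes of non-projective indecomposable
summands of the modules $S\otimes X$, as $X$ ranges over all $E$-modules.
\end{defn}

The evaluation map $S^*\otimes S\to k$ splits after tensoring with $S$, hence
after tensoring with any summand of $S\otimes X$. So
\begin{equation}\label{self}
\text{each $Y\in\cI$ is a summand of $S\otimes S\otimes Y$.}
\end{equation}
In particular $S\otimes Y$ is not projective, and $h_x(Y)\neq0$ by
Lemma~\ref{Sfacts}(4).

\begin{theorem}\label{finite}
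The set $\cI$ is finite, and each of its members is a summand of some
$S\otimes W^{\otimes j}$. The matrix of multiplication by $W$ on $\Z\cI$ is
irreducible, with spectral radius $\theta$.
\end{theorem}

\begin{proof}
If $p^m=2$ then $\cI=\{k\}$, $W$ is projective and $\theta=0$. We count the
resulting $1\times1$ matrix as irreducible. Assume now that $p^m>2$, so that
$\theta>0$.

Make $\cI$ into a directed graph, with as many arrows $Z\to Z'$ as there are
copies of $Z'$ in $Z\otimes W$. Fix $Y\in\cI$, and let $\Gamma$ be the set of
vertices which can be reached from $Y$. Since $U_{p^m-1}(W)=0$, every $W^jY$ is
a linear combination of those with $j<p^m-1$, so $\Gamma$ is finite. By
Lemma~\ref{reach}, it contains $S$. The matrix $A$ of $W$ on $\Z\Gamma$ is
annihilated by $U_{p^m-1}$. It is therefore diagonalizable, with eigenvalues
among the numbers $2\cos(j\pi/p^m)$, $0<j<p^m$.

For $Z\in\Gamma$, let $A_Z$ be the diagonal block of $A$ belonging to the
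strongly connected component of $Z$. We claim that $A_Z$ has spectral radius
$\theta$. Since $A$ is block triangular, $g(A_Z)$ is the corresponding block of
$g(A)$ for every polynomial $g$. So $A_Z$ is also annihilated by $U_{p^m-1}$.
Multiplication by $S\otimes S$ has matrix $U_{q-1}(A)^2$, and its diagonal entry
at $Z$ is positive by \eqref{self}. Hence $U_{q-1}(A_Z)\neq0$, and $A_Z$ has an
eigenvalue $2\cos(j\pi/p^m)$ with $p\nmid j$. This number is Galois conjugate to
$\theta$ if $j$ is odd, and to $-\theta$ if $j$ is even. As $A_Z$ has integer
entries, the claim follows.

Let $w_{Z,Z'}(z)$ be the generating function which counts walks from $Z$ to $Z'$
by length. It is an entry of $(1-zA)^{-1}$, so it has at most a simple pole at
$z=1/\theta$. A walk from $Z$ to itself stays in one component, so $w_{Z,Z}$ is
a diagonal entry of $(1-zA_Z)^{-1}$. By the claim and the Perron--Frobenius
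theorem, $w_{Z,Z}$ does have a pole at $1/\theta$.

Suppose that $Y$ cannot be reached from $S$. Fix a shortest walk from $Y$ to
$S$, of length $l$. We may precede it by any closed walk at $Y$ and follow it by
any closed walk at $S$. The result determines both closed walks, since the first
ends at the last visit to $Y$. Thus
\[
w_{Y,S}(z)\;\geq\; w_{Y,Y}(z)\,z^l\,w_{S,S}(z)\qquad(0<z<1/\theta).
\]
The right side has a double pole at $1/\theta$, which is impossible.

So every $Y\in\cI$ both reaches $S$ and is reached from it. Therefore $\cI$ is
the set $\Gamma$ belonging to $S$, and it is a single component.
\end{proof}

\section{The homomorphisms $d_x$}

The finiteness of $\cI$ provides a substitute for the K\"unneth theorem.

\begin{theorem}\label{dx}
Let $x$ be an additive point of $G$ of level $m$. There are a ring homomorphism
$d_x:a(G)\to\Z[2\cos(\pi/p^m)]$ and a constant $C\geq1$ such that, for every
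module $X$,
\begin{enumerate}
\item $C^{-1}h_x(X)\leq d_x(X)\leq C\,h_x(X)$,
\item $d_x(X^*)=d_x(X)\leq c(X)$, and
\item no Galois conjugate of $d_x(X)$ has absolute value greater than $d_x(X)$.
\end{enumerate}
Further, there is an additive function $f$ on $\Z\cI$, positive on $\cI$, with
$f(X\otimes Y)=d_x(X)f(Y)$ for all $Y\in\cI$.
\end{theorem}

\begin{proof}
Projective $G$-modules are projective over $E$, so we may restrict to $E$. By
Theorem~\ref{finite} there is an additive function $f$ on $\Z\cI$, positive on
$\cI$, with $f(W\otimes Y)=\theta f(Y)$. The real solutions of this equation
form a line, so we may take $f$ to have values in $\Q(\theta)$.

Now $\Z\cI$ is an ideal of the commutative ring $a(E)$. For any $X$, the
function $Y\mapsto f(X\otimes Y)$ is therefore another solution, and so equals
$d_x(X)f$ for some $d_x(X)\in\Q(\theta)$. Clearly $d_x$ is a ring homomorphism.
The number $d_x(X)$ is an eigenvalue of the non-negative integer matrix of $X$
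on $\Z\cI$, with positive eigenvector $f$. So it is an algebraic integer, and it
is the spectral radius of that matrix. This proves (3). It also puts $d_x(X)$ in
$\Z[\theta]$, the ring of integers of the real cyclotomic field $\Q(\theta)$.

Let $\nu(X)$ be the number of non-projective indecomposable summands of
$S\otimes X$. Since $\cI$ is finite, $d_x(X)=f(S\otimes X)/f(S)$ lies between two
positive constant multiples of $\nu(X)$. So does $h_x(X)$, by
Lemma~\ref{Sfacts}(4). This proves (1). We also have $\nu(X^*)=\nu(X)$, because
$S$ is self-dual, and $h_x(X)\leq c(X)$. Applying these to $X^{\otimes n}$ and
taking $n$th roots gives (2).
\end{proof}

Let $r$ be the Krull dimension of $H$. The cohomology of $E$ has Krull dimension
$m$ and is finite over $H$, so $m\leq r$. Hence every $d_x(M)$ lies in
$\Z[2\cos(\pi/p^r)]$, and its conjugates are bounded by $\dim M$. Only finitely
many numbers have these properties, so the following definition makes sense.

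\begin{defn}
For a non-projective module $M$, let $d(M)=\max_x d_x(M)$, where $x$ ranges over
the additive points of $G$.
\end{defn}

By Proposition~\ref{enough}, some $d_x(M)$ is nonzero, and then $d(M)\geq1$ by
Theorem~\ref{dx}(3). Larger fields contribute nothing new.

\begin{lemma}\label{special}
If $K\supseteq k$ is algebraically closed and $x$ is an additive point of $G_K$,
then $d_x(K\otimes M)\leq d(M)$.
\end{lemma}

\begin{proof}
The point $x$ is a surjection of Hopf algebras $K[G]\to K[t]/(P)$. This map, a
linear section of it, and $P$ are all defined over a finitely generated
$k$-subalgebra $R\subseteq K$. Any $k$-algebra homomorphism $R\to k$ specializes
$x$ to an additive point $x'$ of $G$, and $\alpha$ to the corresponding element
$\alpha'$. On a $G$-module $X$, the rank of $(\alpha')^{p-1}$ is at most the
rank of $\alpha^{p-1}$ on $K\otimes X$. Therefore
\[
h_x(K\otimes X)\leq\dim X-p\operatorname{rank}\alpha^{p-1}
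\leq\dim X-p\operatorname{rank}(\alpha')^{p-1}\leq p\,h_{x'}(X).
\]
Taking $X=M^{\otimes n}$ and using Theorem~\ref{dx}(1) gives
$d_x(K\otimes M)\leq d_{x'}(M)$.
\end{proof}

\section{$\fp$-local modules}\label{sec:local}

So far we have finite lists only at closed points. We now use the idempotents
$L_\fp$ to obtain one at every $\fp\in\Proj H$.

Call a module \emph{finite at $\fp$} if it is stably isomorphic to
$L_\fp\otimes X$ with $X$ finite dimensional. By Theorem~\ref{idem}, any stable
map $L_\fp\otimes X\to L_\fp\otimes Y$ has the form
$(1\otimes s)^{-1}(1\otimes g)$ for stable maps
\begin{equation}\label{roof}
X\xrightarrow{\ g\ }\Sigma^{|s|}Y\xleftarrow{\ s\ }Y,\qquad s\in H\setminus\fp .
\end{equation}
Its cone is $L_\fp\otimes\operatorname{cone}(g)$. So the modules finite at $\fp$
form a full triangulated subcategory. An isomorphism in it gives an estimate
whose error term is supported away from $\fp$.

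\begin{lemma}\label{error}
If $L_\fp\otimes X\simeq L_\fp\otimes Y$, there is a module $X'$ with
$\fp\notin\supp X'$ such that, for every module $Q$,
\[
c(X\otimes Q)\leq c(Y\otimes Q)+c(X'\otimes Q).
\]
\end{lemma}

\begin{proof}
Write the isomorphism as in \eqref{roof}. The cones of $g$ and $s$ are killed by
$L_\fp$. Take $X'=\Sigma^{-1}\operatorname{cone}(g)\oplus\operatorname{cone}(s)$,
tensor the two triangles with $Q$, and apply Lemma~\ref{cprops}.
\end{proof}

Next we need a way to recognize finiteness. The argument is the usual one with
ghost maps.

\begin{lemma}\label{compact}
Let $N$ be a $\fp$-local module, of any dimension, such that $\sHom^*(T,N)$ is
finitely generated over $H_\fp$. Then $N\oplus\Sigma N$ is finite at $\fp$.
\end{lemma}

\begin{proof}
Put $N_0=N$. Suppose that $N_i$ is $\fp$-local and that $\sHom^*(T,N_i)$ is
finitely generated. A finite set of homogeneous generators defines a triangle
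\[
F_i\longrightarrow N_i\xrightarrow{\ g_i\ }N_{i+1}\longrightarrow\Sigma F_i ,
\]
in which $F_i$ is a finite sum of suspensions of $L_\fp\otimes T$ and
$\sHom^*(T,g_i)=0$. Then $N_{i+1}$ is $\fp$-local, and $\sHom^*(T,N_{i+1})$
embeds in $\sHom^*(T,\Sigma F_i)$. It is therefore finitely generated, since
$H_\fp$ is Noetherian, and we may continue.

Let $l$ be the Loewy length of $kG$. The module $N$ has a filtration of length
$l$ with semisimple layers, and each $g_i$ kills all stable maps from semisimple
modules. By induction on $j$, the composite $g_{j-1}\cdots g_0$ is stably zero
on the $j$th term of the filtration. So $N\to N_l$ is stably zero, and $N$ is a
stable summand of its fibre $N'$. By the octahedral axiom, $N'$ is an iterated
extension of $F_0,\dots,F_{l-1}$, so it is finite at $\fp$. If $e$ is the
projection of $N'$ onto $N$, then the cone of $1-e$ is $N\oplus\Sigma N$.
\end{proof}

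\begin{theorem}\label{locallist}
Let $M$ be a non-projective module and let $\fp\in\Proj H$. There are modules
$Z_1,\dots,Z_l$, with $l\geq1$ and $\fp\in\supp Z_i$, integers $a_{ij}\geq0$, and
real numbers $f_i>0$, such that
\[
L_\fp\otimes Z_i\otimes M\simeq L_\fp\otimes\bigoplus_jZ_j^{\oplus a_{ij}}
\qquad\text{and}\qquad
\sum_ja_{ij}f_j\leq d(M)f_i .
\]
\end{theorem}

\begin{proof}
Let $\kappa$ be the residue field of $\Proj H$ at $\fp$, and let $K$ be its
algebraic closure. The inclusion $\kappa\subseteq K$ defines a closed point
$\fm$ of $\Proj(K\otimes H)$ lying over $\fp$. Let $x$ be an additive point of
$G_K$ attached to $\fm$ by Proposition~\ref{enough}, with subgroup $E$, and let
$\cI=\{Y_1,\dots,Y_l\}$. Define the $a_{ij}$ by
\[
Y_i\otimes M\cong\bigoplus_jY_j^{\oplus a_{ij}}\oplus(\text{free}),
\]
and put $f_i=f(Y_i)$. The required inequality follows from Theorem~\ref{dx} and
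Lemma~\ref{special}.

Let $P_i=KG\otimes_{KE}Y_i$. Induction and the projection formula give
\begin{equation}\label{induced}
P_i\otimes M\cong\bigoplus_jP_j^{\oplus a_{ij}}\oplus(\text{free}).
\end{equation}
The module $P_i$ is not projective, since
$\sHom_{G_K}(P_i,K)=\sHom_E(Y_i,K)\neq0$. It is a summand of a module induced
from some $S\otimes X$. All composition factors of $X$ are trivial, so that
induced module is filtered by copies of $P_x$. Hence $\supp P_i=\{\fm\}$.

The $P_i$ and the isomorphisms \eqref{induced} are defined over a finite
extension $K'$ of $\kappa$ inside $K$. Let $P_i'$ be the resulting
$K'G$-modules. Their support is the $K'$-rational point $\fm'$ below $\fm$. Let
$N_i$ be $P_i'$ regarded as a $kG$-module, usually of infinite dimension. By
adjunction,
\[
\sHom^*_G(T,N_i)=\sHom^*_{G_{K'}}(K'\otimes T,P_i'),
\]
and this is nonzero because $K'\otimes T$ contains every simple $K'G$-module.

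A homogeneous element of $K'\otimes H$ outside $\fm'$ acts on $P_i'$ with
projective cone, and so acts invertibly on this group. Thus $N_i$ is
$\fp$-local, and the group equals its localization at $\fm'$. As a module over
$(K'\otimes H)_{\fm'}$ it is finitely generated and supported only at $\fm'$, so
it has finite length. The graded residue field at $\fm'$ is finite over the one
at $\fp$. Indeed, their degree zero parts are $K'$ and $\kappa$, and the smaller
one contains a unit of positive degree. So the group also has finite length over
$H_\fp$.

By Lemma~\ref{compact}, $N_i\oplus\Sigma N_i\simeq L_\fp\otimes Z_i$ for a finite
dimensional module $Z_i$. Since $N_i$ is not projective, $\fp\in\supp Z_i$.
Finally, restriction of scalars turns \eqref{induced} into
$N_i\otimes M\simeq\bigoplus_jN_j^{\oplus a_{ij}}$. Adding this to its suspension
gives the required stable isomorphism.
\end{proof}

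\section{The growth of tensor powers}

We can now assemble the local calculations, by induction on the dimension of the
support. Each dimension costs one factor of $n$.

\begin{theorem}\label{main}
Let $M$ be a non-projective module over a finite group scheme $G$. There is a
constant $C$ such that, for all $n\geq1$,
\[
d(M)^n\;\leq\;c(M^{\otimes n})\;\leq\;C\,n^{\cx(M)-1}d(M)^n .
\]
In particular, $\gamma_G(M)=\max_xd_x(M)$.
\end{theorem}

\begin{proof}
Write $d=d(M)$, and recall that $d\geq1$. The lower bound holds because
$d_x(M)^n=d_x(M^{\otimes n})\leq c(M^{\otimes n})$ for every $x$.

For $D\geq0$, let $\mathcal{C}_D$ be the class of modules $Z$ for which
\[
c(Z\otimes M^{\otimes n})=O(n^Dd^n).
\]
By Lemma~\ref{cprops}, this is a thick tensor ideal. We prove by induction on
$D$ that it contains every module whose support has dimension at most $D$. The
upper bound is then the case $Z=M$, by Theorem~\ref{supports}(1).

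By Theorem~\ref{supports}(3), it suffices to find, for each $\fp$ whose closure
$V(\fp)$ has dimension at most $D$, one module in $\mathcal{C}_D$ with support
$V(\fp)$. Let $B$ be any module with support $V(\fp)$, and take $Z_i$, $a_{ij}$
and $f_i$ from Theorem~\ref{locallist}. Each $Z_i\otimes B$ has support
$V(\fp)$. Put
\[
b_i(n)=c(Z_i\otimes B\otimes M^{\otimes n}).
\]
Lemma~\ref{error} provides modules $X_i'$, \emph{independent of $n$}, with
$\fp\notin\supp X_i'$ and
\[
b_i(n+1)\;\leq\;\sum_ja_{ij}b_j(n)+c(X_i'\otimes B\otimes M^{\otimes n}).
\]
The support of $X_i'\otimes B$ is a proper closed subset of $V(\fp)$. So the last
term is zero if $D=0$, and is $O(n^{D-1}d^n)$ by induction if $D>0$.

Let $\mu(n)=\max_i b_i(n)/(f_id^n)$. Since $\sum_ja_{ij}f_j\leq df_i$, we obtain
$\mu(n+1)\leq\mu(n)$ if $D=0$, and $\mu(n+1)\leq\mu(n)+O(n^{D-1})$ if $D>0$. In
either case $\mu(n)=O(n^D)$, so $Z_1\otimes B\in\mathcal{C}_D$.
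\end{proof}

The questions of Benson and Symonds now become questions about the $d_x$.

\begin{corollary}\label{answers}
Let $G$ be a finite group scheme over any field of characteristic $p$, let $r$
be the Krull dimension of its cohomology, and let $M$ be a module.
\begin{enumerate}
\item $\gamma_G(M)$ is an algebraic integer in $\Z[2\cos(\pi/p^r)]$, and none of
its conjugates exceeds it in absolute value.
\item For fixed $G$, only finitely many values of $\gamma_G$ lie below any given
bound.
\item $\gamma_G(M\otimes M^*)=\gamma_G(M)^2$.
\item If $1<\gamma_G(M)<2$, then $\gamma_G(M)=2\cos(\pi/p^m)$ for some $m\leq r$.
\end{enumerate}
\end{corollary}

\begin{proof}
We may extend the field, and we may assume that $M$ is not projective, since
otherwise $\gamma_G(M)=0$. Then (1) follows from Theorems~\ref{dx}
and~\ref{main}. It implies (2), because a number field contains only finitely
many integers whose conjugates obey a given bound. For (3), note that
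$d_x(M\otimes M^*)=d_x(M)^2$ for every $x$.

In (4), all conjugates of $\gamma_G(M)$ are real and lie in $(-2,2)$. By
Kronecker's theorem and (1), $\gamma_G(M)=2\cos(\pi/n)$ for some $n$, and
$n\geq4$. The field $\Q(\cos(\pi/n))$ has conductor $n$ if $n$ is odd and $2n$
if $n$ is even. It lies in $\Q(\cos(\pi/p^r))$, whose conductor divides $p^r$ if
$p$ is odd and $2^{r+1}$ if $p=2$. So $n$ divides $p^r$.
\end{proof}

\section{Some final examples}

The first example shows that the ring in Corollary~\ref{answers}(1) is the
smallest possible, and that all the values allowed by (4) occur. It recovers the
calculation for $SL_2(p^m)$ in \cite{BS}.

\begin{prop}
If $E\subset\Ga$ has order $p^m$, then $\gamma_E(W)=2\cos(\pi/p^m)$.
\end{prop}

\begin{proof}
Since $U_{p^m-1}(W)=0$ in $a(E)$, every $d_x(W)$ is a root of $U_{p^m-1}$. The
largest root is $\theta$, and it is attained at the given embedding.
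\end{proof}

When $E$ is the Klein four group, $\alpha$ is zero on $W$ and has rank one on
$W\otimes W$. Thus $h_x(W)=h_x(W\otimes W)=2$, while $d_x(W)=\sqrt2$. So the
Margolis homology of $M$ alone does not give the growth rate.

The exponent in Theorem~\ref{main} is also best possible. If $G$ is elementary
abelian of rank $r$ and $M=\Omega k$, then $\cx(M)=r$ and $\gamma_G(M)=1$, while
$c(M^{\otimes n})=\dim\Omega^nk$ grows like $n^{r-1}$.

Between the two bounds the behaviour can be less regular, as Meng \cite{Meng}
observed. For the Klein four group and $M=\Omega k\oplus\Omega^{-1}k$, we have
\[
c(M^{\otimes n})=\sum_j\binom nj\bigl(2|n-2j|+1\bigr),
\]
which has the order of $\sqrt n\,2^n$. This sequence satisfies no linear
recurrence with constant coefficients, although by Theorem~\ref{locallist} the
local problems are all governed by finite matrices.

\appendix

\section{Computing $d_x$}

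It is not necessary to know $\cI$ in order to evaluate $d_x$. Write $[X:S]$ for
the multiplicity of $S$ as a summand of an $E$-module $X$, and let
\[
\rho(z)=U_{p^m-1}(z)/(z-\theta)=\sum_{j=0}^{p^m-2}\rho_jz^j .
\]

\begin{prop}
We have $d_x(X)=\varphi(X)/\varphi(k)$, where
\[
\varphi(X)=\sum_j\rho_j\,[X\otimes W^{\otimes j}:S]
\qquad\text{and}\qquad
[X:S]=\dim\frac{\sigma\ker(\alpha|_X)+\alpha X}{\alpha X}.
\]
\end{prop}

\begin{proof}
The right side of the last formula is additive in $X$ and equals $1$ for $X=S$.
It vanishes on every other indecomposable module, by the proof of
Lemma~\ref{extend}. So it is $[X:S]$.

Since $(W-\theta)\rho(W)=0$, we have $\varphi(W\otimes X)=\theta\varphi(X)$.
Hence $\varphi$ restricts to a multiple of $f$ on $\Z\cI$, and
$\varphi(S\otimes X)=d_x(X)\varphi(S)$. On $\mathbf{R}\cI$, the operator
$\rho(W)$ is $\rho(\theta)$ times the Perron--Frobenius projection, so
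$\varphi(S)\neq0$. Finally, $S=U_{q-1}(W)$ gives
$\varphi(S\otimes X)=U_{q-1}(\theta)\varphi(X)$. Dividing this by the same
equation for $X=k$ gives the result.
\end{proof}

\end{document}
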